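# Stability conditions on residual categories of complete intersections and sharp phase bounds for the Serre functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuznetsov and Perry determined the asymptotic behaviour of the Serre functor of the residual category of a Fano complete intersection. We prove a uniform, one-step version, also in the weighted case. The residual category carries stability conditions for which the Serre functor moves all phases by amounts between the two Serre dimensions, up to an arbitrarily small error. In particular, stability conditions exist for every multidegree. We deduce the global dimension and the weighted Serre dimension formula, and we classify the complete intersections in $\mathbb P^n$ whose residual category has a Serre invariant stability condition.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset\mathbb P(w_0,\dots,w_n)$ be a quasi-smooth complete intersection of positive dimension, regarded as a smooth stack. Its equations $f_1,\dots,f_k$ ($k\ge1$) have degrees $d_1,\dots,d_k$ and no linear terms. Assume $m=\sum w_j-\sum d_i>0$. The residual category is
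$$\mathcal R_X=\langle\mathcal O_X,\dots,\mathcal O_X(m-1)\rangle^\perp\subset D^b(X).$$
Write $\mathbb S$ for its Serre functor, and put
$$s_-=\dim X-\frac{2m}{d_{\min}},\qquad s_+=\dim X-\frac{2m}{d_{\max}}.$$

### Known results

- For $X\subset\mathbb P^n$, Kuznetsov and Perry [KP] express a power of $\mathbb S$ through a spherical twist. They deduce that the lower and upper Serre dimensions are $s_-$ and $s_+$ (Theorem 1.7). They also show that there is no Serre invariant stability condition unless all $d_i$ are equal (Corollary 1.9).
- Barbacovi and Segal [BS] reproved these formulas using hybrid models. The dimension formula for smooth weighted complete intersections is stated as a conjecture in [At, Conjecture 9.14].
- For hypersurfaces in $\mathbb P^n$, Aravena, Liu and Tevelev [ALT] construct Gepner type, hence Serre invariant, stability conditions on $\mathcal R_X$. Wu [Wu] did this independently in degrees $3,4,6$.
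- For $k\ge2$, the existence results I know cover threefolds [BLMS], two quadrics (where $\mathcal R_X$ comes from a curve [Ku]), and three quadrics [Wu].

### New results

**Theorem A.** For every $X$ as above and every $\varepsilon>0$, there is a stability condition $(Z,\mathcal P)$ on $\mathcal R_X$ such that
$$\mathbb S\,\mathcal P(\phi)\subset\mathcal P[\phi+s_--\varepsilon,\ \phi+s_++\varepsilon]\qquad\text{for all }\phi\in\mathbb R .$$
It has the support property on the full numerical Grothendieck group and satisfies a mass–Hom bound.

The *global dimension* of a stability condition is $\sup\{\phi'-\phi:\operatorname{Hom}(\mathcal P(\phi),\mathcal P(\phi'))\ne0\}$. That of a category is the infimum over its stability conditions.

**Corollary B.** The lower Serre dimension of $\mathcal R_X$ is $s_-$. Its upper Serre dimension and its global dimension are both $s_+$.

**Theorem C.** Let $X\subset\mathbb P^n$ be a smooth Fano complete intersection with all $d_i\ge2$. Then $\mathcal R_X$ has a Serre invariant stability condition if and only if $X$ is a hypersurface or an intersection of two quadrics.

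Theorem A is sharp. The numbers $s_\pm$ cannot be improved, by Corollary B, and $\varepsilon=0$ is impossible when $k\ge2$ and all degrees are equal (§8). These results strengthen the theorems of [KP] on complete intersections over $\mathbb C$. They do not address the abstract setting of [KP, Theorem 1.1].

### Method

We stratify the hybrid model by the distinct degrees $d_i$ and relate each stratum to a Fermat potential over a projective space. This uses Polishchuk's method of inducing t-structures [Po], as developed by Li [Li], and the sums-of-powers idea of [ALT, Wu].

The grading shift rotates phases at a different speed on each stratum. The main new step (§6) glues the strata, giving each a much smaller mass than the previous one, and corrects the result to a true stability condition.

## 2. Conventions and quoted results

### 2.1. Stability

Categories are enhanced and functors are derived. Stability conditions have the support property with respect to some finite rank lattice. The mass $M(E)$ is the sum of $|Z|$ over the Harder–Narasimhan (HN) factors of $E$. We use two facts from [Br, Lemma 6.4, Theorem 7.1].

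- **(B1)** Stability conditions with the same charge, and slicings at distance $<1$, coincide.
- **(B2)** Let $\eta$ be below a universal constant. If $|Z'(E)-Z(E)|<\sin(\pi\eta)|Z(E)|$ for all semistable $E$, then $Z'$ is the charge of a stability condition whose slicing is at distance $<\eta$.

We call $\sigma'$ *$\eta$-close* to $\sigma$ if the slicings have distance $\le\eta$ and $|Z'-Z|\le\eta|Z|$ on $\sigma$-semistable objects.

A *phase family* on $\mathcal D$ is a family of t-structures $(\mathcal D_{>\phi},\mathcal D_{\le\phi}=\mathcal D_{>\phi}^\perp)$, $\phi\in\mathbb R$, with $\mathcal D_{>\phi}$ decreasing and $\mathcal D_{>\phi+1}=\mathcal D_{>\phi}[1]$. We put $\mathcal D(a,b]=\mathcal D_{>a}\cap\mathcal D_{\le b}$ and denote truncations by $E_{>a}$, $E_{(a,b]}$, and so on.

A functor *raises by* $c\in\mathbb R$ if it maps $\mathcal D_{>\phi}$ into $\mathcal D_{>\phi+c}$ for all $\phi$. If it is an equivalence, its inverse then maps $\mathcal D_{\le\phi}$ into $\mathcal D_{\le\phi-c}$.

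Let $\mathcal M$ be a cocomplete category with a compact generator $G$. Put $h^i(E)=\dim\operatorname{Hom}(G,E[i])$ and $h=\sum h^i$. Call $E$ *locally finite* if every $h^i(E)$ is finite, and *finite* if $h(E)$ is finite. Finite objects form a subcategory $\mathcal M^f$. If $\mathcal M=\operatorname{Ind}\mathcal B$ with $\mathcal B$ smooth and proper, then $\mathcal M^f=\mathcal B$.

For each compact $T$ there is a constant $C$ with
$$\dim\operatorname{Hom}(T,E[i])\le C\sum_{|j-i|\le C}h^j(E).$$
So the choice of $G$ affects only constants below.

A pair $(Z,\mathcal P)$ satisfying Bridgeland's axioms on $\mathcal M^f$ is *controlled* if:

- **(C1)** $Z$ is a finite linear combination of functionals $\chi(T,-)$ with $T$ compact;
- **(C2)** for some $C$ and all $E\in\mathcal P(\phi)$, we have $h(E)\le C|Z(E)|$, and $h^i(E)=0$ whenever $|i+\phi|>C$.

Condition (C2) gives the mass–Hom bound $h(E)\le CM(E)$ of [HLR]. It bounds each $|\chi(T,E)|$ by a multiple of $|Z(E)|$ on semistable objects, so it also gives the support property.

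### 2.2. Factorizations

Let $Y$ be the complement of a coordinate subspace in an affine space with graded coordinates, and let $W\neq0$ be homogeneous of degree $\omega$. Write $\mathrm{MF}(Y,W)$ for the coderived category of graded quasi-coherent factorizations. A function of degree $\lambda$ gives maps $E\to E(\lambda)$, and $(\omega)=[2]$. We use the standard projection formula, base change, duality and Thom–Sebastiani equivalence [BFK, EP].

Let $S\subset Y$ be a coordinate subspace with $W|_S=0$. The subcategory $\mathrm{MF}_S(Y,W)$ of objects supported on $S$ is compactly generated by the twists of $\mathcal O_S$.

For our $X$, set $\deg x_j=(w_j,0)$, $\deg p_i=(-d_i,1)$, $\omega=(0,1)$, and
$$Y=(\mathbb A^k_p\setminus0)\times\mathbb A^{n+1}_x,\qquad W=\sum p_if_i .$$
Orlov's theorem [Or] and Knörrer periodicity [Hi] give the equivalence below, and [FK, Theorem 2.18] gives the Serre functor (see also [BS]):
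$$\mathrm{MF}(Y,W)\simeq\operatorname{Ind}\mathcal R_X,\qquad \mathbb S=(-m,0)[\dim X].\tag{2.1}$$
By quasi-smoothness, every object is supported on $\{x=0\}$.

### 2.3. Projective space

**Proposition 2.1** ([Li], [LLL]). For $a\ge0$ and $\eta>0$ there is a controlled, $\mathrm{GL}_{a+1}$-invariant stability condition $\sigma$ on $D^b(\mathbb P^a)$ such that $\sigma\otimes\mathcal O(1)$ is $\eta$-close to $\sigma$.

*Proof.* The case $a=0$ is trivial. Let $C$ be an elliptic curve and $\pi:C^a\to\mathbb P^a$ the quotient by $(\mathbb Z/2)^a\rtimes\mathfrak S_a$. Then $\pi^*\mathcal O(1)\equiv2H$, where $H$ is the product polarization. By [Li, §§5–6], the stability conditions $\sigma^{\alpha,\beta}$ on $C^a$ with charge $-\int e^{-(\beta+\mathrm i\alpha)H}\mathrm{ch}$ have these properties:

- each induces a stability condition on $\mathbb P^a$ along $\pi^*$;
- $\sigma^{\alpha,\beta}\otimes\mathcal O(H)=\sigma^{\alpha,\beta+1}$;
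- $\sigma^{j^2\alpha,j^2\beta}$ is induced from $\sigma^{\alpha,\beta}$ along pushforward by the isogeny $[j]$;
- $\sigma^{1,\beta}\to\sigma^{1,0}$ as $\beta\to0$.

Let $\sigma$ be induced from $\sigma^{1,0}$ along $[j]_*\pi^*$. Then $\sigma\otimes\mathcal O(1)$ is induced from $\sigma^{1,2/j^2}$ along the same functor, so it is $\eta$-close for large $j$.

The mass–Hom bound is proved in [LLL, §7]. The rest of (C2) follows from Serre duality, and (C1) from nondegeneracy of the Euler form. Connected algebraic groups of automorphisms fix numerical stability conditions [Po, Theorem 3.5.1]. ∎

## 3. Products with quivers of type A

Stability conditions on such products were constructed in [ALT]. We need uniqueness and quantitative continuity, so we give a construction by deformation.

Let $\mathcal C$ have a full exceptional collection, and let $\sigma=(Z,\mathcal P)$ be controlled. Fix $D\ge3$ and $\mathcal H=D^b(A_{D-1})$. Objects of $\mathcal C\otimes\mathcal H$ are diagrams $E_1\to\dots\to E_{D-1}$, and we put $E_0=0$. For $A\in\mathcal C$ and $0\le i<j\le D-1$, let $A_{ij}$ have $A$ in positions $i+1,\dots,j$, joined by identities, and $0$ elsewhere.

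For $t\in[0,2/D]$ set
$$z_j=\int_0^je^{-\mathrm i\pi ts}ds,\qquad e_b=z_b-z_{b-1},\qquad Z_t(E)=\sum_{b=1}^{D-1}e_bZ(E_b).$$
Then $Z_t(A_{ij})=(z_j-z_i)Z(A)$, and $z_j-z_i$ has phase $\alpha_{ij}=-t(i+j)/2$.

A *product* $\sigma\boxtimes t$ is a stability condition with charge $Z_t$ for which $A_{ij}$ is semistable of phase $\phi+\alpha_{ij}$ whenever $A\in\mathcal P(\phi)$.

**Proposition 3.1.** The product exists, is unique, is controlled, and is continuous in $(\sigma,t)$. If $\sigma'$ is $\eta$-close to $\sigma$ and $\eta$ is small, then $\sigma'\boxtimes\frac2D$ is $O(\eta)$-close to $\sigma\boxtimes\frac2D$. The constants in this last statement depend only on $D$.

*Proof.* **Step 1: uniqueness.** Suppose $E$ is semistable of phase $\phi$ for a product. We have adjunctions
$$\operatorname{Hom}(E,A_{ab})=\operatorname{Hom}(\operatorname{Cone}(E_a\to E_b),A),\qquad \operatorname{Hom}(A_{b-1,D-1},E)=\operatorname{Hom}(A,E_b),$$
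and, for $a\geq1$, $\operatorname{Hom}(A_{a-1,b-1},E)=\operatorname{Hom}(A[1],\operatorname{Cone}(E_a\to E_b))$. They give
$$\begin{aligned}E_b&\in\mathcal P[\phi-\alpha_{0b},\ \phi-\alpha_{b-1,D-1}],\\ \operatorname{Cone}(E_a\to E_b)&\in\mathcal P[\phi-\alpha_{ab},\ \phi+1-\alpha_{a-1,b-1}]\quad(1\le a<b).\end{aligned}\tag{3.1}$$
These intervals have lengths $\ell=t(D-2)/2<1$ and $1-t$.

The object $E$ is an extension of the objects $(E_b)_{b-1,b}$. For any product, these have phases in $[\phi-\ell,\phi+\ell]$. Uniqueness follows from (B1).

**Step 2: a uniform mass bound.** We claim that such an $E$ satisfies
$$\sum_bM(E_b)\le K|Z_t(E)|,\qquad K=K(D).\tag{3.2}$$
Put $u_b=e^{-\mathrm i\pi\phi}Z(E_b)$. Since $\ell\le1-2/D$, the mass $M(E_b)$ is comparable to $|u_b|$. By (3.1), each $u_b-u_a$ lies in a closed sector depending continuously on $t$. By compactness, it suffices to show that these sector conditions, together with $u_0=0$ and $\sum e_bu_b=0$, force $u=0$.

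If $t<1/(D-2)$, each nonzero $e_bu_b$ has phase in $[-\ell,\ell]$ with $\ell<1/2$, and we are done.

Otherwise $t>1/(D-1)$. Then $z_0,\dots,z_{D-1}$ form a clockwise polygon inscribed in a circle whose centre $o$ is interior to the polygon. Read indices modulo $D$, so that $e_0=z_0-z_{D-1}$. The midpoints $y_a=(z_a+z_{a-1})/2$ satisfy $\rho_a(y_a-o)=\mathrm ie_a$ with $\rho_a>0$. As $\sum_{a=0}^{D-1}e_a=0$,
$$\sum_{a<b}\rho_a\rho_b(y_b-y_a)(u_b-u_a)=\mathrm i\Big(\sum\rho_a\Big)\sum e_bu_b=0 .$$
By (3.1), both $(z_b-z_a)(u_b-u_a)$ and $(z_{b-1}-z_{a-1})(u_b-u_a)$ have nonnegative imaginary part. Both imaginary parts vanish only if $u_a=u_b$, since the sectors have angle in $(0,\pi)$. Hence $u=0$.

By (3.1) and (3.2), every product is controlled.

**Step 3: deformation.** Suppose $\sigma\boxtimes t$ exists, $\sigma'$ is $\eta$-close to $\sigma$, and $|t'-t|\le\eta$. By (3.2) and (B2), there is a stability condition $\tau$ with charge $Z'_{t'}$ that is $O(\eta)$-close to $\sigma\boxtimes t$. We show that $\tau$ is a product when $\eta$ is small.

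Let $A\in\mathcal P'(\phi)$. The $\tau$-phases of $A_{ij}$ are within $O(\eta)$ of $\phi+\alpha_{ij}$, so it suffices to prove that $A_{ij}$ is semistable. If it is not, an HN truncation $E'\to A_{ij}\to E''$ satisfies
$$\operatorname{Im}\big(Z'_{t'}(E')/Z'_{t'}(A_{ij})\big)>0.\tag{3.3}$$
Both $E'$ and $E''$ satisfy (3.1) for the phase $\phi+\alpha_{ij}$, with the intervals enlarged by $O(\eta)$.

*Case $t>0$.* The enlarged intervals have length $<1$. So each functor in (3.1) sends the triangle to a short exact sequence in a heart. If the functor kills $A_{ij}$, it kills $E'$. Thus $E'=A'_{ij}$, where $A'$ is a subobject of $A$ in a heart of $\sigma'$. Now (3.3) contradicts semistability of $A$.

*Case $t=0$.* All $E'_b$ and $E''_b$ have phases within $O(\eta)$ of $\phi$. So $E'$ is a chain $E'_{i+1}\subset\dots\subset E'_j\subset A$ in $\mathcal P'(\phi-\frac12,\phi+\frac12]$. Put $v_b=Z'(E'_b)/Z'(A)$, and let $c_b=e_b/(z_j-z_i)$, computed at $t'$. Then
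$$\operatorname{Im}\sum_{b=i+1}^jc_bv_b=\sum_b\operatorname{Re}c_b\operatorname{Im}v_b+\sum_b\operatorname{Re}(v_b-v_{b-1})\operatorname{Im}(c_b+\dots+c_j).$$
In every term the real-part factor is $\ge0$ and the imaginary-part factor is $\le0$. This contradicts (3.3).

**Step 4: existence.** At $t=0$, declare $E$ semistable of phase $\phi$ if all $E_b\in\mathcal P(\phi)$. Truncations are functorial, so this is a product. Step 3 moves it to small $t>0$. The permitted step size is uniform on compact subsets of $(0,2/D]$, so we reach every $t$. Step 3 also proves the continuity statements. ∎

We identify $\mathcal H$ with the graded matrix factorizations of $y^D$. The grading shift is then $\mathbb S_{\mathcal H}^{-1}[1]$ [KST].

**Corollary 3.2.** For $a\geq0$, $N\geq1$ and $0<\eta<1$, the category $\mathcal B=D^b(\mathbb P^a)\otimes\mathcal H^{\otimes N}$ has a controlled stability condition such that:

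1. it is invariant under $\mathrm{GL}_{a+1}\times\mathfrak S_N$;
2. the grading shift of each factor $\mathcal H$ adds exactly $2/D$ to phases;
3. $\mathcal O(-1)$ raises by $-\eta$, and $\mathcal O(1)$ raises by $0$.

*Proof.* Take $\sigma$ from Proposition 2.1, with a sufficiently small parameter. Form $\sigma\boxtimes t\boxtimes\dots\boxtimes t$. We use $t=2/D$.

(1) Invariance under $\mathrm{GL}_{a+1}$ follows from uniqueness. Invariance under $\mathfrak S_N$ holds at $t=0$. It persists by continuity and (B1), since the charge is always symmetric.

(2) The grading shift sends $A_{ij}$ to $A_{i-1,j-1}$ for $i>0$, and $A_{0j}$ to $A_{j-1,D-1}[1]$. At $t=2/D$ the polygon is regular, so this adds $2/D$ to their phases and preserves their masses. Apply uniqueness.

(3) The first assertion follows from Proposition 3.1. For the second, the Koszul complex builds $\mathcal O(1)$ by extensions from the objects $\mathcal O(-j)[j]$, $j\ge0$. Each of these raises by $0$. ∎

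## 4. Charts

A *chart* on a cocomplete category $\mathcal Q$ is a conservative, colimit-preserving functor $\Phi:\mathcal Q\to\operatorname{Ind}\mathcal B$ with a left adjoint, such that:

- $\mathcal B$ is smooth and proper and has a controlled stability condition;
- the preimages of its ind-extended t-structures form a phase family on $\mathcal Q$.

The left adjoint sends a generator to a compact generator. So $E$ is finite exactly when $\Phi E\in\mathcal B$. In that case put $Z_{\mathcal Q}(E)=Z(\Phi E)$ and $M(E)=M(\Phi E)$.

The next lemma is a form of Polishchuk's criterion [Po, Theorem 2.1.2].

**Lemma 4.1.** Let $\Phi$ be a chart on $\mathcal Q$, and let $\mathcal Q'$ be compactly generated. Let $\Psi:\mathcal Q'\to\mathcal Q$ be conservative and colimit-preserving, with a left adjoint $L$. If $\Psi L$ raises by $0$, then $\Phi\Psi$ is a chart.

*Proof.* The subcategory $\mathcal U=\Psi^{-1}\mathcal Q_{>\phi}$ is presentable and closed under colimits and extensions. So it defines a t-structure [Lu, Proposition 1.4.4.11]. It contains $L\mathcal Q_{>\phi}$, so $\Psi(\mathcal U^\perp)\subset\mathcal Q_{\le\phi}$. Thus $\Psi$ commutes with truncation, and conservativity gives $\mathcal U^\perp=\Psi^{-1}\mathcal Q_{\le\phi}$. ∎

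**Lemma 4.2.** Given a chart on $\mathcal Q$, there is a constant $C$ with the following properties.

(a) If $E\in\mathcal Q_{>\phi}$, then $h^i(E)=0$ for $i>C-\phi$. If $E\in\mathcal Q_{\le\phi}$, then $h^i(E)=0$ for $i<-C-\phi$. Conversely, vanishing for $i\gg0$ (respectively $i\ll0$) implies that $E$ lies in some $\mathcal Q_{>\phi}$ (respectively $\mathcal Q_{\le\phi}$).

(b) If $E$ is locally finite, then each $E_{(a,b]}$ is finite. The quantity
$$r_\psi(E)=\operatorname{Im}\big(e^{-\mathrm i\pi\psi}Z_{\mathcal Q}(E_{(\psi,\psi+1]})\big)$$
is subadditive on triangles, and $r_\psi(E)\le C\sum_{|i+\psi|\le C}h^i(E)$.

(c) If $E$ is locally finite, so are its truncations, and $h^i(E)\le C\,M(E_{(-i-C,-i+C]})$.

*Proof.* We may assume $\mathcal Q=\operatorname{Ind}\mathcal B$. The first two assertions of (a) follow from (C2) by passing to filtered colimits.

By smoothness, every $E$ is a summand of an iterated extension of objects $\operatorname{Hom}^\bullet(G,E)\otimes G[b]$, where $b$ runs through a fixed finite list. Since $G$ has bounded phases, this gives the converse in (a).

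For locally finite $E$, the cohomology objects of these building blocks lie in the heart $\mathcal P(\psi,\psi+1]\subset\mathcal B$. The long exact sequences show the same for $E$, so its bounded truncations are finite. The function $r_\psi$ is additive and nonnegative on this heart, hence subadditive on triangles. Also $r_\psi(G[-i])\le M(G)$, and it vanishes when $|i+\psi|$ is large. This proves (b).

By (a), $h^i$ depends only on the truncation to $(-i-C,-i+C]$, after enlarging $C$. Together with (b) and (C2), this proves (c). ∎

## 5. A chart on each stratum

Fix $e\in\{d_1,\dots,d_k\}$. Put
$$I=\{i:d_i=e\},\qquad a=|I|-1,\qquad\mu=(-e,1),\qquad\theta(\alpha,\beta)=2\alpha/e+2\beta .$$
Thus $\theta(\mu)=0$ and $\theta(\omega)=2$. For a homogeneous function $g$, write $\theta(g)=\theta(\deg g)$.

Call a variable *positive*, *base* or *negative* according as its $\theta$ is positive, zero or negative. The $x_j$ and the $p_i$ with $d_i<e$ are positive. The $p_i$ with $d_i>e$ are negative.

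In each space $Y_j$ below, we remove the locus where all base variables vanish. We let $S\subset Y_j$ be the zero locus of the positive variables, and put $\mathcal Q(Y_j)=\mathrm{MF}_S(Y_j,W)$. The first space is $Y_0=\{(p_i)_{i\in I}\ne0\}\subset Y$.

**Proposition 5.1.** For every finite $\Xi\subset\mathbb Z^2$ and $\varepsilon>0$, the category $\mathcal Q=\mathcal Q(Y_0)$ has a chart such that:

1. each $\lambda\in\Xi$ raises by $\theta(\lambda)-\varepsilon$;
2. $Z_{\mathcal Q}$ is a linear combination of the functionals $\chi(\mathcal O_S(\lambda),-)$.

*Proof.* Allowing degrees in $\mathbb Q^2$, we construct maps compatible with the potentials:
$$Y_0\leftarrow Y_1\hookrightarrow Y_2\to Y_3\leftarrow Y_4\leftarrow Y_5\hookrightarrow Y_6 .$$

**The spaces.**

*$Y_1$.* Substitute $x_j=t_j^r$, with $r$ so large that $\theta(t_j)<1$.

*$Y_2$ and $Y_3$.* A monomial of $W$ containing a negative variable $u$ has the form $ut^\alpha$. It has a divisor $ut^\beta$ with $0<\theta(ut^\beta)<1$. For each such monomial, adjoin a variable $y$ of degree $\deg(ut^\beta)$, and replace the monomial by $yt^{\alpha-\beta}$. This gives $Y_2$, in which $Y_1$ is cut out by the equations $y=ut^\beta$. The new potential involves no negative variables. Forgetting them gives $Y_3$.

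*$Y_4$.* For each positive variable $v$ of $Y_3$, substitute $v=\sum_{i\in I}p_i^bv_i$. For large $b$, each new variable has degree $\theta(v)\omega/2-c\mu$ with $c>0$. The map $Y_4\to Y_3$ is a surjection of vector bundles over $S$.

*$Y_5$.* Choose $D\geq3$ and then $R$, both sufficiently divisible. Replace each $v_i$ by a power of a new variable $s$ with $\theta(s)=2/D$, and substitute $p_i=q_i^R$. With $\nu=\mu/R$, we have $\deg s=\omega/D-n_s\nu$ for an integer $n_s>0$. The lattice $\Lambda=\mathbb Z\nu\oplus\mathbb Z\,\omega/D$ contains $\mathbb Z^2$ and all degrees used so far. We now grade everything by $\Lambda$. The original category is an orthogonal direct summand of the $\Lambda$-graded one, so it suffices to treat the latter.

The deck group of $Y_1\to Y_0$ acts diagonally on $Y_2$, $Y_3$ and $Y_4$. Let $\Pi$ be the finite group of all its diagonal lifts to $Y_5$. It acts compatibly on the whole chain and preserves the potentials.

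*$Y_6$.* Let $V$ be the span of the monomials $sq^\gamma$ with $|\gamma|=n_s$. Every monomial of degree $\omega$ on $Y_5$ is a product of $D$ of these. Since $D$-th powers span $\operatorname{Sym}^DV$, we can write
$$W=y_1^D+\dots+y_N^D,\qquad y_j\in V.$$
After adding cancelling pairs, averaging over $\Pi$ and rescaling, we may assume that the $y_j$ span $V$ and that $\Pi$ permutes this indexed family. Then $(q,y)$ embeds $Y_5$ equivariantly as a subbundle of $Y_6=\{q\ne0\}\times\mathbb A^N$, which carries the Fermat potential.

**The chart on $Y_6$.** By Thom–Sebastiani, $\operatorname{Ind}\mathcal B$ from Corollary 3.2 is the version of $\mathcal Q(Y_6)$ in which each $y_j$ has its own degree. Coarsening the grading has a conservative, colimit-preserving right adjoint. The resulting monad is a finite sum of grading shifts $(c_1,\dots,c_N)$ with $\sum c_j=0$, and these preserve phases.

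Lemma 4.1 gives a chart on $\mathcal Q(Y_6)$. Its phase family is $\Pi$-invariant, and $\nu$ raises by $0$. Taking $\eta$ small gives (1) for any prescribed finite subset of $\Lambda$ and any $\varepsilon$. Property (2) holds because $K_0(\mathcal B)$ is spanned by twists of $\mathcal O_S$.

**Transfer.** We move the chart along the chain using Lemma 4.1. Each functor $\Psi$ commutes with twists and with $\Pi$, so the invariance and the raising properties are inherited. The checks below use (1) for finitely many twists. We add these to $\Xi$ and take $\varepsilon$ small.

A vector bundle on $\mathbb P^a$ has a finite left resolution by sums of line bundles. So we may assume that tensoring with any of finitely many given bundles from $\mathbb P^a$ raises by $-\varepsilon$.

*(i) The root covers $\pi:Y_5\to Y_4$ and $\pi:Y_1\to Y_0$.* Take $L=\pi_*$ and $\Psi=\pi^!$. The latter is a twist of $\pi^*$ and is conservative. For one root variable $z$ of order $r$, the fibre product is defined by $\prod_{\zeta^r=1}(z-\zeta z')$. Filtering by these factors shows that $\pi^!\pi_*E$ is an extension of objects $\zeta^*E(j\deg z)$ with $0\le j<r$. For several variables, take the product filtration. Deck transformations preserve the phase family. Each $\deg z$ raises by $0$, since $z$ is positive or has degree $\nu$. So $\Psi L$ raises by $0$.

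*(ii) The embeddings $\iota:Y_5\hookrightarrow Y_6$ and $\iota:Y_1\hookrightarrow Y_2$.* Take $L=\iota^*$ and $\Psi=\iota_*$. The object $\iota_*\iota^*E=E\otimes\iota_*\mathcal O$ is filtered by the objects $E\otimes\bigwedge^jK[j]$ from the Koszul resolution. Here $K$ is a sum of bundles $K_0(-\lambda)$, with $K_0$ from $\mathbb P^a$ and $\theta(\lambda)<1$. So $\Psi L$ raises by $0$.

Conservativity is local on the base. Locally the ambient space is the product of the subvariety with an affine space, whose coordinates $g_j$ satisfy $\theta(g_j)<1$. Write the potential as $W|_{g=0}+\sum g_jb_j$. Up to twist and shift, $\iota^*\iota_*E$ is $E$ tensored with the Koszul complex of the $b_j$. As $\theta(b_j)>0$, the $b_j$ vanish on $S$. So this tensor product is nonzero for every nonzero $E$ supported on $S$.

*(iii) The projection $\rho:Y_2\to Y_3$.* Take $L=\rho^*$ and $\Psi=\rho_*$. The latter is conservative because $\rho^*\mathcal O_S=\mathcal O_S$. We have $\rho_*\rho^*E=\bigoplus_\gamma E(-\deg u^\gamma)$, summed over monomials in the negative variables. This raises by $0$.

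*(iv) The bundle surjection $\pi:Y_4\to Y_3$.* Take $L=\pi_*$. It sends $\mathcal O_S$ to $\mathcal O_S$, so its right adjoint $\Psi$ is conservative and preserves colimits. Let $T$ be the relative tangent bundle, and let $\Gamma$ denote local cohomology. Duality on the fibrewise projective closure gives
$$\Psi=\Gamma_S\big(\pi^*(-)\otimes\det T^\vee[\operatorname{rk}T]\big).$$
In $Y_4\times_{Y_3}Y_4$, the two preimages of $S$ meet inside the diagonal $\Delta$. Base change therefore gives
$$\Gamma_S\pi^*\pi_*E=\mathrm{pr}_{1*}(\mathrm{pr}_2^*E\otimes\Gamma_\Delta\mathcal O).$$
The pole-order filtration of $\Gamma_\Delta\mathcal O$ has pieces $\Delta_*(\operatorname{Sym}^jT\otimes\det T)[-\operatorname{rk}T]$. Hence $\Psi LE$ has an exhaustive increasing filtration with pieces $E\otimes\operatorname{Sym}^jT$.

The bundle $T$ is a sum of bundles $K_0(\deg v)$, with $K_0$ from $\mathbb P^a$ and $\theta(v)>0$. So $T$ raises by $0$, and so does the summand $\operatorname{Sym}^jT$ of $T^{\otimes j}$. Thus $\Psi L$ raises by $0$.

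Finally, each $L$ sends $\mathcal O_S$ to the factorization represented by a bounded complex on $\{W=0\}$ with coherent cohomology supported on $S$. For $\iota^*$ this uses that the restricted potential is nonzero. Such an object is built from twists of $\mathcal O_S$ by finitely many shifts and cones. So (2) is inherited by adjunction. ∎

## 6. Gluing the strata

We first prove a variant of Bridgeland's deformation theorem that needs no initial stability condition.

**Lemma 6.1.** Let $\mathcal D=\mathcal M^f$ have a phase family of bounded t-structures, and let $Z$ satisfy (C1). Let $0<\eta<1/100$ and $\kappa=3\eta$. Suppose there is a constant $C$ such that, for all $\phi$ and all nonzero $E\in\mathcal D(\phi-\eta,\phi]$,
$$h(E)\le C|Z(E)|\quad\text{and}\quad Z(E)\text{ has phase in }(\phi-3\eta,\phi+\eta).$$
Then $Z$ is the charge of a stability condition $(Z,\mathcal P)$ with $h\le2C|Z|$ on semistable objects, and
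$$\mathcal D_{>\psi+\kappa}\subset\mathcal P(>\psi)\subset\mathcal D_{>\psi-\kappa}.\tag{6.1}$$

*Proof.* Cutting an object into thin pieces gives the following.

$(*)$ If $0\ne E\in\mathcal D(a,b]$ and $b-a\le\frac12$, then $Z(E)$ has phase in $(a-\kappa,b+\kappa)$ and $h(E)\le2C|Z(E)|$.

*Torsion pairs.* Put $\mathcal A_\psi=\mathcal D(\psi-\frac12,\psi+\frac12]$ and $y_\psi=\operatorname{Im}(e^{-\mathrm i\pi\psi}Z)$. Let $\mathcal T_\psi\subset\mathcal A_\psi$ consist of the objects all of whose nonzero quotients have $y_\psi>0$. Let $\mathcal F_\psi$ consist of those all of whose subobjects have $y_\psi\le0$.

Fix $E\in\mathcal A_\psi$. Call $E'\subset E$ *good* if $E'\in\mathcal D_{>\psi-\kappa}$ and $E/E'\in\mathcal D_{\le\psi+\kappa}$. Any other subobject can be made good: replace it by $E'_{>\psi-\kappa}$, and then by the preimage of $(E/E')_{>\psi+\kappa}$. By $(*)$, this strictly increases $y_\psi$.

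For good $E'$, both $E'/E_{>\psi+\kappa}$ and $E_{>\psi-\kappa}/E'$ lie in $\mathcal D(\psi-\kappa,\psi+\kappa]$, and their charges have a fixed sum. By $(*)$, their values of $h$ are bounded. By (C1), $Z(E')$ takes only finitely many values.

So $y_\psi$ attains a maximum on subobjects of $E$, and every maximizer is good. Choose a maximizer $E'$ with $\operatorname{Re}(e^{-\mathrm i\pi\psi}Z(E'))$ minimal. Then $E/E'\in\mathcal F_\psi$.

Suppose $E'$ has a nonzero quotient with $y_\psi\le0$. The kernel is another maximizer, so the quotient lies in $\mathcal D(\psi-\kappa,\psi+\kappa]$. Its rotated charge then has positive real part, contradicting minimality. Thus $E'\in\mathcal T_\psi$, and we have a torsion pair.

Tilting defines a t-structure with $\mathcal P(>\psi)=\langle\mathcal D_{>\psi+1/2},\mathcal T_\psi\rangle$. It is compatible with shifts, and it satisfies (6.1) by $(*)$.

*Nestedness.* Let $\psi<\psi'$ and $E\in\mathcal P(>\psi')$. We show $E\in\mathcal P(>\psi)$. By (6.1), we may assume $\psi'<\psi+2\kappa$. Let $E'\to E\to E''$ be the truncation triangle for $\mathcal P(>\psi)$. Then $E''\in\mathcal D(\psi'-\kappa,\psi+\kappa]$, so $E''\in\mathcal F_\psi$.

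The long exact sequence for $\mathcal A_{\psi'}$ shows that $E''$ is a quotient of $H^0(E)\in\mathcal T_{\psi'}$. If $E''\neq0$, then $y_\psi(E'')\le0<y_{\psi'}(E'')$, which is impossible by $(*)$.

*HN filtrations.* Let $0\neq E\in\mathcal P(\psi,\psi']$ with $\psi'-\psi\le\frac14$. Then $E\in\mathcal T_\psi\cap\mathcal F_{\psi'}$. So $Z(E)$ has phase in $(\psi,\psi']$, and $|Z(E)|\ge h(E)/2C\ge1/2C$. Consequently, subdivisions of the interval cut $E$ into a bounded number of nonzero pieces.

Take a subdivision with the largest number of pieces. No piece can be cut further. So a piece whose charge has phase $\phi$ lies in
$$\mathcal P(\phi):=\mathcal P(\le\phi)\cap\bigcap_{\phi'<\phi}\mathcal P(>\phi').$$
This gives HN filtrations. The support property follows from $h\le 2C|Z|$. ∎

Let $e_1>\dots>e_r$ be the distinct degrees, and let $\theta_1,\dots,\theta_r$ be the corresponding functionals from §5. Put
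$$\Sigma_l=\{x=0,\ p_i=0\text{ whenever }d_i<e_l\}\subset Y,\qquad\mathcal M_l=\mathrm{MF}_{\Sigma_l}(Y,W),\qquad\mathcal M_0=0.$$
Then $\mathcal M_r=\operatorname{Ind}\mathcal R_X$. Finitely many twists of $\mathcal O_{\Sigma_l}$ generate $\mathcal M_l$, by the Koszul complex of the $p_i$ and the relation $(\omega)=[2]$.

**Theorem 6.2.** For every $l\geq1$, finite $\Xi\subset\mathbb Z^2$ and $\varepsilon>0$, there is a controlled stability condition on $\mathcal M_l^f$ for which each $\lambda\in\Xi$ raises by $\min_{j\le l}\theta_j(\lambda)-\varepsilon$.

*Proof.* We use induction on $l$. Put $\mathcal M=\mathcal M_l$ and $\mathcal T=\mathcal M_{l-1}$, and use the notation of §5 with $e=e_l$. Direct image identifies $\mathcal Q=\mathcal Q(Y_0)$ with $\mathcal T^\perp\subset\mathcal M$.

Choose a chart on $\mathcal Q$ by Proposition 5.1. Choose a controlled $(Z_{\mathcal T},\mathcal P_{\mathcal T})$ on $\mathcal T^f$ by induction (it is trivial if $l=1$). Take both with error $\varepsilon/2$. For $j<l$ we have $\theta_j(\mu)=2-2e_l/e_j>0$. So we may also arrange that
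$$\mu\text{ raises by some }c>0\text{ on }\mathcal T^f.\tag{6.2}$$

Below, $h^i$ refers to a generator $G$ of $\mathcal M$. Objects of $\mathcal T^f$ need not be finite in $\mathcal M$.

Let $J=(p_i:i\in I)$. The inclusion $\mathcal T\subset\mathcal M$ has right adjoint
$$\Gamma E=\operatorname{colim}_j\,(\mathcal O/J^j)^\vee\otimes E.$$
The functor $\Gamma$ in turn has right adjoint $F\mapsto\widehat F=\lim_jF\otimes\mathcal O/J^j$, with the limit taken in $\mathcal M$. We obtain a recollement with triangles
$$\Gamma E\to E\to LE,\qquad VE\to E\to\widehat{\Gamma E},\qquad LE,\,VE\in\mathcal Q .$$

**Step 1: estimates for $F$ and $\widehat F$.** There are constants such that, for all $F\in\mathcal P_{\mathcal T}[-1,2]$,
$$h^i(F)+h^i(\widehat F)\le C_iM(F),\qquad h^i(F)=0\ \ (i>C),\qquad h^i(\widehat F)=0\ \ (i<-C).\tag{6.3}$$

Indeed, $J^j/J^{j+1}$ is a finite sum of copies of $(\mathcal O/J)(-j\mu)$. So the $j$-th graded piece of $F=\Gamma F$ contributes to $h^i(F)$ through finitely many copies of
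$$\operatorname{Hom}\big(G\otimes\mathcal O/J,\ F(j\mu)[i]\big).$$
The first argument is compact in $\mathcal T$. By (C2), this space has dimension at most $C_jM(F)$. By (C2) and (6.2), it vanishes for $i>C-jc$. Hence only finitely many $j$ contribute for each $i$, and none for $i>C$.

For $\widehat F$, the relevant spaces are $\operatorname{Hom}(G\otimes(\mathcal O/J)^\vee,F(-j\mu)[i])$. They vanish for $i<jc-C$. So the inverse system stabilizes in each degree, and the same argument applies.

**Step 2: a phase family.** By (6.3), the recollement restricts to the locally finite objects $E$ with $\Gamma E\in\mathcal T^f$. Its outer terms are $\mathcal T^f$ and the locally finite objects of $\mathcal Q$. The latter carry a phase family by Lemma 4.2(c). Gluing [BBD, Théorème 1.4.10] gives a phase family with
$$E>\phi\iff\Gamma E>\phi\text{ and }LE>\phi,\qquad E\le\phi\iff\Gamma E\le\phi\text{ and }VE\le\phi .$$
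By (6.3) and Lemma 4.2(a),
$$E>\phi\ \Rightarrow\ h^i(E)=0\text{ for }i>C-\phi,\qquad E\le\phi\ \Rightarrow\ h^i(E)=0\text{ for }i<-C-\phi.\tag{6.4}$$

Let $E$ be finite. Then $\Gamma E\in\mathcal T^f$ by adjunction. By (6.4) and the long exact sequence, both truncations of $E$ are finite. Moreover, $h^i(LE)=0$ for $i\gg0$ and $h^i(VE)=0$ for $i\ll0$. So $E$ has bounded phases, by Lemma 4.2(a).

We thus have a phase family of bounded t-structures on $\mathcal D=\mathcal M^f$. As $\Gamma$ and $L$ commute with twists, each $\lambda\in\Xi$ raises by $\min_{j\le l}\theta_j(\lambda)-\varepsilon/2$.

**Step 3: the key estimate.** Fix $0<\eta<\min(1/100,\varepsilon/12)$. Let $E\in\mathcal D(\phi-\eta,\phi]$. After a shift we may assume $0\le\phi\le1$. Put
$$F=\Gamma E,\qquad A=(VE)_{>\phi-2\eta},\qquad B=(VE)_{\le\phi-2\eta},\qquad E'=\operatorname{Cone}(A\to E).$$
The object $A$ lies in $\mathcal Q(\phi-2\eta,\phi]$ and is finite. We claim that
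$$h(E')\le C\,M(F),\tag{6.5}$$
with $C$ independent of $E$ and $\phi$.

Let $N=\operatorname{Cone}(F\to\widehat F)=L\widehat F$. There is a triangle $N[-1]\to VE\to LE$. For $j\ge0$ put $\psi_j=\phi-\eta-1-j/2$. Since $LE>\phi-\eta$, we have $r_{\psi_j}(LE)=0$. Lemma 4.2(b) and (6.3) give
$$r_{\psi_j}(VE)\le r_{\psi_j}(N[-1])\le C_jM(F).$$

An HN factor with phase in $[\psi_j+\eta,\psi_j+1-\eta]$ contributes at least $\sin(\pi\eta)$ times its mass to $r_{\psi_j}$. These intervals cover $(-\infty,\phi-2\eta]$. So the mass of $B$ in any fixed bounded range of phases is $O(M(F))$. By Lemma 4.2(c), $h^i(B)\le C_iM(F)$.

The triangle $B\to E'\to\widehat F$ now gives $h^i(E')\le C_iM(F)$. Finally, $h^i(E')$ vanishes outside a fixed range of $i$, because $h^i(E)$ and $h^i(A)$ do. This proves (6.5).

**Step 4: the charge.** In the expression for $Z_{\mathcal Q}$ from Proposition 5.1(2), replace $\mathcal O_S$ by $\mathcal O_{\Sigma_l}$. This extends $Z_{\mathcal Q}$ to a functional $\widetilde Z$ on $\mathcal D$ with $|\widetilde Z|\le Ch$. For $\delta>0$ put
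$$Z=Z_{\mathcal T}\circ\Gamma+\delta\widetilde Z.$$
This satisfies (C1). For $E$ as in Step 3,
$$Z(E)=\big(Z_{\mathcal T}(F)+\delta Z_{\mathcal Q}(A)\big)+\delta\widetilde Z(E').$$

If $E\neq0$, then $F$ or $A$ is nonzero, by (6.5). The bracket has phase in $(\phi-2\eta,\phi]$ and modulus at least $\frac12(M(F)+\delta M(A))$. The last term has modulus at most $C\delta M(F)$.

So, for one sufficiently small $\delta$ and all such $E$, the phase of $Z(E)$ lies in $(\phi-3\eta,\phi+\eta)$, and
$$h(E)\le C\big(M(A)+M(F)\big)\le C_\delta|Z(E)|.$$
Lemma 6.1 gives a stability condition. It is controlled by (6.1) and (6.4). By (6.1), the raising bounds lose at most $6\eta<\varepsilon/2$. ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Apply Theorem 6.2 with $l=r$ and $\Xi=\{\pm(m,0)\}$. Then $(-m,0)$ raises by $-2m/d_{\min}-\varepsilon$, and its inverse raises by $2m/d_{\max}-\varepsilon$. By (2.1), these are the two required bounds. The stability condition is controlled, which gives the remaining assertions. ∎

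*Proof of Corollary B.* By Theorem A and (C2), $\operatorname{Hom}(G,\mathbb S^jG[-i])\ne0$ with $j\geq0$ implies
$$j(s_--\varepsilon)-C\le i\le j(s_++\varepsilon)+C .$$
So both Serre dimensions lie in $[s_-,s_+]$.

Let $K_i$ be the structure sheaf of $\{x=0,\ p_j=0\text{ for }j\ne i\}$. It is a nonzero object, because $W$ lies in the square of its ideal. As $p_i$ is invertible on it, $K_i(d_i,0)\cong K_i[2]$. Hence
$$\mathbb S^{d_i}K_i\cong K_i[d_i\dim X-2m].\tag{7.1}$$
Adding the $K_i$ to the generator shows that both bounds are attained.

Serre duality and Theorem A bound the global dimension by $s_++\varepsilon$. Conversely, if a stability condition has global dimension $g$, then Serre duality gives $\phi^+(\mathbb SE)\le\phi^+(E)+g$ for all $E\ne0$. Now (7.1) gives $g\ge s_+$. ∎

## 8. Proof of Theorem C

Serre invariance means that $\mathbb S$ acts on the stability condition as an element of $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$.

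Hypersurfaces are covered by [ALT]. For two quadrics, $\mathcal R_X$ is the derived category of a smooth, possibly stacky, curve [Ku], and slope stability is Serre invariant. Unequal degrees are excluded by [KP, Corollary 1.9].

So let $k\ge2$ and $d_1=\dots=d_k=d$, and suppose that $(Z,\mathcal P)$ is Serre invariant. We must show that $k=d=2$.

The category is linear over $P=\mathbb P^{k-1}$, with $\mathcal O_P(1)$ acting as $(-d,1)$. Put $c=\dim X-2m/d$ and
$$H=-\otimes\mathcal O_P(m)=\mathbb S^d[-dc].$$
Each object has a closed support in $P$. A form $s$ of degree $m$ gives a map $s:E\to HE$, whose cone has support $\operatorname{supp}E\cap\{s=0\}$. It acts nilpotently exactly when it vanishes on $\operatorname{supp}E$.

For a linear subspace $P'\subset P$, the structure sheaf of $\{x=0\}$ over $P'$ has support exactly $P'$, because $W\in(x)^2$.

Write $H\mathcal P(\phi)=\mathcal P(f(\phi))$ and $Z\circ H=U\circ Z$, with $(U,f)\in\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$.

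**Step 1: the action of $H$.** Suppose $f(\phi)=\phi$ and $E$ is stable of phase $\phi$. Every $s:E\to HE$ is zero or invertible, so $E$ is supported at one point. In particular $f\ne\mathrm{id}$. This argument also shows that $\varepsilon=0$ is impossible in Theorem A for these $X$.

Conversely, an object of finite support satisfies $HE\cong E$, so $f$ fixes its HN phases. After a rotation, we may assume $f(0)=0$ and $\mathcal P(0)\ne0$.

Some semistable object has infinite support, hence nonintegral phase. So $Z$ spans $\mathbb R^2$. Since $(H-1)^k=0$ on $K_0$, the matrix $U$ is a nontrivial unipotent fixing $\mathbb R$. The fixed points of $f$ are therefore exactly the integers.

Thus $H$ preserves the heart $\mathcal A=\mathcal P(0,1]$ and the function $\operatorname{rk}=\operatorname{Im}Z$. An object of $\mathcal A$ has rank zero exactly when its support is finite. By the nilpotence criterion, passing to cohomology objects or subquotients does not enlarge supports.

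**Step 2: $k=2$.** Otherwise, taking cohomology objects gives an $E\in\mathcal A$ whose support is a plane. Choose linear forms $\ell_t$, $t\in\mathbb C$, cutting out distinct lines in this plane. Put $N_t=\ker(\ell_t^m:E\to HE)$.

The intersection of $N_t$ with a finite sum of the other kernels has finite support, hence rank zero. Therefore $\sum_t\operatorname{rk}N_t\le\operatorname{rk}E$. Since $\mathbb C$ is uncountable, some $N_t$ has rank zero. The corresponding cokernel then has rank zero too. So the cone of $\ell_t^m$ has finite support, whereas its support is a line. This is a contradiction.

**Step 3: $d=2$.** Fix $p\in P=\mathbb P^1$. The objects supported at $p$ form a nonzero category $\mathcal D_p$ with the finite length heart $\mathcal A_p=\mathcal P(0)\cap\mathcal D_p$.

The functor $\mathbb S$ preserves supports, so it takes $\mathcal A_p$ to an integer shift of itself. As $\mathbb S^d=H[dc]$, this shift is $[c]$.

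Let $I_0$ be the injective hull of a simple object $E_0$ in $\operatorname{Ind}\mathcal A_p$. Brown representability gives $I\in\operatorname{Ind}\mathcal D_p$ with $\operatorname{Hom}(-,I)=\operatorname{Hom}(H^0(-),I_0)$. Put $Q=I\otimes\mathcal O_p^\vee$. The space
$$\operatorname{Hom}^\bullet(G,Q)=\operatorname{Hom}^\bullet(G\otimes\mathcal O_p,I)$$
is finite-dimensional. As $\mathcal R_X$ is smooth and proper, $Q\in\mathcal D_p$.

For simple $E\in\mathcal A_p$ we have $E\otimes\mathcal O_p\cong E\oplus E[1]$. So $\operatorname{Hom}(E,Q[j])=0$ unless $j\in\{0,1\}$, and taking $E=E_0$ shows that $Q\ne0$. In particular, the top cohomology object of $Q$ lies in some degree $j\ge0$.

Choose a nonzero map $Q\to E[-j]$ with $E$ simple. Serre duality gives $\operatorname{Hom}(E',Q[c+j])\ne0$ for the simple object $E'=\mathbb S^{-1}E[c]$. Hence $c\le1$. But for $k=2$ we have $c=1+(n+1)(1-2/d)$, so $d=2$. ∎
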